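\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[A power law for Buffon's needle problem]{A power law for Buffon's needle problem in every dimension and codimension}
\author{Claude}
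\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le k<d$, and let $E\subset\R^d$ be a compact Ahlfors $k$-regular set which is uniformly far from $k$-planes at all locations and scales. We show that the projections of the $\eps$-neighbourhood of $E$ onto $k$-planes have mean volume at most $C(\log(1/\eps))^{-c}$. This covers every $k$-dimensional self-similar set with the open set condition that does not lie in a $k$-plane.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $1\le k<d$. The Favard measure of a set $F\subset\R^d$ is the mean size of its orthogonal projections onto $k$-planes,
\[
\Fav(F)=\int_{G(d,k)}\mathcal H^k(\pi_VF)\,dV .
\]
If $E$ is compact and purely $k$-unrectifiable, and $\mathcal H^k(E)<\infty$, then $\Fav(E)=0$ by the Besicovitch--Federer theorem \cite{Ma2}. The closed $\eps$-neighbourhoods $E(\eps)$ then satisfy $\Fav(E(\eps))\to0$, and Buffon's needle problem asks for the rate. Write $N=\log(1/\eps)$. For the sets considered below, Mattila \cite{Ma1} showed that $\Fav(E(\eps))\gtrsim1/N$, so a negative power of $N$ is the best kind of bound one can expect.

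Most work on this problem concerns $d=2$ and $k=1$. The first rates, of inverse tower type, are due to Peres and Solomyak \cite{PS}; see also Tao \cite{Ta}. Nazarov, Peres and Volberg \cite{NPV} proved the bound $N^{-c}$, $c<1/6$, for the four-corner Cantor set. Power laws, or bounds of the form $N^{-c/\log\log N}$, were then found for the gasket and for classes of rational product sets \cite{BV1,LZ,BLV,LM}. For self-similar sets with equal ratios and no rotations, Bond and Volberg \cite{BV2} obtained
\[
\Fav(E(\eps))\lesssim e^{-c\sqrt{\log N}} .
\]
We refer to \cite{La} for a survey, and to \cite{CSS,CDD,JMMR} for recent results on random and deterministic Cantor sets. D\k{a}browski \cite{Dab} treated all planar Ahlfors regular sets. On the four-corner set his estimate is a negative power of $\log\log\log N$.

Much less is known in higher dimensions. Marshall \cite{Mar} proved power laws for rational product sets in $\R^d$ with $k=1$. Orponen \cite{Or} quantified the Besicovitch--Federer theorem for all $k$ and $d$, assuming large projections in an open set of directions at every scale. The higher-dimensional form of the general problem is raised in \cite{Dab}, and we know of no power law for a general class of sets with $k\ge2$.

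We prove such a law for all $k$ and $d$, with no self-similarity or arithmetic structure. The hypotheses are that, for all $x\in E$ and $0<\rho\le\diam E$,
\begin{gather}
C_0^{-1}\rho^k\le\mathcal H^k(E\cap B(x,\rho))\le C_0\rho^k,\label{eq:reg}\\
\sup_{y\in E\cap B(x,\rho)}\dist(y,L)\ge\beta\rho\quad\text{for every affine $k$-plane }L.\label{eq:nf}
\end{gather}

\begin{theorem}[Main theorem]\label{thm:main}
Let $E\subset\R^d$ be a compact set of diameter $1$ satisfying \eqref{eq:reg} and \eqref{eq:nf}. There are $C,c>0$, depending only on $d,k,C_0,\beta$, such that
\[
\Fav(E(\eps))\le C\Bigl(\log\frac1\eps\Bigr)^{-c},\qquad0<\eps\le\tfrac12 .
\]
\end{theorem}

\begin{corollary}\label{cor:ss}
The same bound, with $C$ and $c$ depending on $E$, holds for every self-similar set $E\subset\R^d$ of dimension $k$ which satisfies the open set condition and is not contained in a $k$-plane. Rotations and unequal ratios are allowed.
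\end{corollary}

\begin{corollary}\label{cor:flat}
Let $E$ be compact, of diameter $1$, and satisfy \eqref{eq:reg}. Let $0<\beta,t<1$ and assume $\Fav(E)\ge t$. Then $E\cap B(x,\rho)$ lies within distance $\beta\rho$ of a $k$-plane for some $x\in E$ and some $\rho\in[\exp(-Ct^{-C}),1]$, where $C=C(d,k,C_0,\beta)$.
\end{corollary}

The proof rests on an idea of Hern\'andez, Mateu and Prat \cite{HMP}. To bound the Calder\'on commutators, they place the graph of a function $A$ in the family of curves $\lambda x-A(x)$, control the Cauchy integral of each curve by its geometry, and then use holomorphy in $\lambda$. These curves are the images of the graph under real-linear maps. Up to a scalar factor and a M\"obius change of parameter, the maps are
\[
L_\lambda\zeta=\zeta+\lambda\bar\zeta,\qquad\zeta\in\C,\quad|\lambda|<1 .
\]
Our starting point is that $L_\lambda$ collapses to a multiple of an orthogonal projection as $|\lambda|\to1$. We apply the family to planar images of slices of $E$. Non-flatness makes their Cauchy integrals large at $\lambda=0$, and holomorphy keeps them large along most radii. Near the unit circle this forces many points of $E$ to have almost the same projection.

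Section~\ref{sec:prelim} fixes notation, states the central proposition and outlines its proof. Section~\ref{sec:sums} contains the geometric lemmas. The family of Cauchy integrals is studied in Section~\ref{sec:family}, and pairs of points with close projections are counted in Section~\ref{sec:pairs}. The theorem and its corollaries are proved in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} comments on their limits.

\section{Preliminaries}\label{sec:prelim}

Balls are closed, and implicit constants depend only on $d,k,C_0,\beta$. We write $|\cdot|$ both for Lebesgue measure and for the Euclidean norm of a vector or matrix.

\subsection{Basic results}
A compact set $E$ is \emph{admissible} if $\diam E\ge1$ and \eqref{eq:reg}, \eqref{eq:nf} hold. Similarities of ratio at least $1$ preserve admissibility. We put $\mu=\mathcal H^k|_E$.

We use David's cubes (\cite[Appendix~1]{Da}; see also \cite[Section~2]{To}). These are nested Borel partitions $\D_j$ of $E$, $j\ge0$, such that each $Q\in\D_j$ has a centre $z_Q$ with
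\[
E\cap B(z_Q,c_02^{-j})\subset Q,\qquad\diam Q\le2^{-j},\qquad\mu(Q)\approx2^{-jk},
\]
where $1\ge c_0\gtrsim1$. Dilation by $2^j$ turns such a cube into a cube of generation $0$ of an admissible set.

Applying \eqref{eq:nf} repeatedly, we find $w_0,\dots,w_{k+1}$ in $E\cap B(x,\rho)$, each at distance at least $\beta\rho$ from the affine span of the previous ones. The vectors $v_l=w_l-w_0$ then satisfy
\begin{equation}\label{eq:simplex}
\Bigl|\sum_{l=1}^{k+1}t_lv_l\Bigr|\gtrsim\rho\max_l|t_l|,\qquad t_l\in\R .
\end{equation}

It is convenient to replace projections by matrices. Let $\M$ be the set of real $k\times d$ matrices with $|M|\le1/2$. If $V$ is the row space of $M$, then $|MF|=(\det MM^T)^{1/2}\mathcal H^k(\pi_VF)$. Invariance under $O(d)$ therefore gives
\begin{equation}\label{eq:fav}
\int_\M|MF|\,dM=c_{d,k}\Fav(F).
\end{equation}
If $J$ is a ball or cube of size $\ell$ in the space of $q\times d$ matrices, and $v\ne0$, then
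\begin{equation}\label{eq:small}
|\{M\in J:|Mv|\le t\}|\lesssim\Bigl(\frac t{\ell|v|}\Bigr)^q|J| .
\end{equation}
Indeed, $Mv/|v|$ is a column of $M$ in a suitable orthonormal basis. For the same reason, the factors multiply when we impose conditions on two orthogonal vectors, or on disjoint sets of rows.

\subsection{Melnikov's identity}
The Menger curvature of a triangle in $\C$ is
\[
c(x_1,x_2,x_3)=\frac{4\operatorname{Area}(x_1,x_2,x_3)}{|x_1-x_2||x_2-x_3||x_3-x_1|}=\frac{2\sin(\text{angle at }x_1)}{|x_2-x_3|}.
\]
Melnikov's identity \cite{Me,MV} states that, for a positive measure $\nu$ on $\C$ with bounded density and compact support,
\begin{equation}\label{eq:mel}
\int\Bigl|\int\frac{d\nu(y)}{x-y}\Bigr|^2d\nu(x)=\frac16\iiint c(x_1,x_2,x_3)^2\,d\nu\,d\nu\,d\nu .
\end{equation}

\subsection{Crowded points}\label{sec:crowded}
Let $E$ be admissible, $Q_0\in\D_0$, $n\ge1$ an integer, $r=2^{-n}$ and $K\ge1$. Define
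\begin{align*}
S_M&=\bigl\{z\in Q_0:\ \mu\{w\in Q_0:|M(z-w)|\le r\}>Kr^k\bigr\},\\
G&=\bigl\{M\in\M:\ \mu(S_M)\le n^{-10}\mu(Q_0)\bigr\}.
\end{align*}
Thus $G$ consists of the matrices for which very few points have a crowded image. It is invariant under $M\mapsto OM$, $O\in O(k)$.

\begin{proposition}\label{prop:main}
There are $\gamma_1,\gamma_2>0$, depending only on $d,k,C_0,\beta$, such that $|G|\lesssim n^{-\gamma_2}$ when $K=n^{\gamma_1}$.
\end{proposition}

Whenever this setting is in force, we assume that $n$ is large and write $\mu$ for $\mu|_{Q_0}$. Let $\Pi$ denote the first $k-1$ rows of $M$, and $a$ its last row. A \emph{slab} is the preimage under $\Pi$ of a half-open cube of the grid $r\mathbb Z^{k-1}$, and $U(z)$ is the slab containing $z$. For $k=1$ the only slab is $\R^d$.

\begin{lemma}\label{lem:max}
There is a constant $C_1$ such that, for each $M\in G$, there is a set $B_M$ with $\mu(B_M)\lesssim n^{-10}$ and the following property. For $z\in Q_0\setminus B_M$ and $\rho\ge r$,
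\begin{align}
\mu\{w:|M(z-w)|\le\rho\}&\le C_1K\rho^k,\label{eq:maxa}\\
\mu\{w\in U(z):|a\cdot(z-w)|\le\rho\}&\le C_1K\rho\,r^{k-1}.\label{eq:maxb}
\end{align}
\end{lemma}

\begin{proof}
The image under $M$ of $\mu|_{Q_0\setminus S_M}$ gives mass at most $Kr^k$ to every set of diameter at most $r$. So, for $C_1$ large, both inequalities hold for this restricted measure with $C_1/2$ in place of $C_1$. If one of them fails for $\mu$, then $S_M$ carries at least half the mass of the set on its left-hand side. We apply Besicovitch's covering theorem to $M_*\mu$ on $\R^k$ for \eqref{eq:maxa}, and to the image of each $\mu|_U$ under $w\mapsto a\cdot w$ for \eqref{eq:maxb}. It shows that the points where a failure occurs have measure $\lesssim\mu(S_M)$.
\end{proof}

\subsection*{Outline of the proof of Theorem \ref{thm:main}}
The theorem follows by using Proposition~\ref{prop:main} on many consecutive blocks of $n$ scales. To prove the proposition, we add a row $b$ to $M$ and map each slab into $\C$ by $z\mapsto a\cdot z+ib\cdot z$. Let $I(\lambda)$ be the total $L^2$ energy of the Cauchy integrals of the resulting measures after deformation by $L_\lambda$. We establish three estimates.

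\begin{enumerate}
\item \emph{At the origin.} For most matrices, $I(0)$ is almost of order $n$.
\item \emph{Along radii.} By holomorphy, the set of $\theta$ with $I((1-\delta)e^{i\theta})<\delta^\alpha I(0)$ has measure at most a power of $\delta$, however small $\alpha>0$ is.
\item \emph{Near the circle.} On average over $M\in G$, we have $I(1-\delta)\lesssim K^2(n\delta^{\sigma/6}+\delta^{-2})$, for a fixed $\sigma>0$.
\end{enumerate}
For $\delta=n^{-1/3}$ and $\alpha$ much smaller than $\sigma$, these are compatible only if $G$ is small. The first and third estimates come from one geometric fact, with which we begin.

\section{Sums of non-flat sets}\label{sec:sums}

Here we show that a sum of two points of admissible sets is rarely close to a third admissible set. Additive energy estimates of this type go back to Dyatlov and Zahl \cite{DZ}; see \cite{ClT,Kh} for higher dimensions. We include a direct proof, since we need uniform constants.

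\begin{lemma}\label{lem:step}
There is $\eta_0>0$ with the following property. If $E_1,E_2,E_3$ are admissible, $x\in E_1$ and $y\in E_2$, then $\dist(z+w,E_3)\ge\eta_0$ for some $z\in E_1\cap B(x,1)$ and $w\in E_2\cap B(y,1)$.
\end{lemma}

\begin{proof}
Let $T$ and $q$ be large integers, to be chosen in this order. Put $H=2^{q(k+2)}$ and $\eta_0=2^{-qH}$, and suppose that the conclusion fails. Let $Y$ be the $\eta_0$-neighbourhood of $E_1\cap B(x,1)$, and let $Z=E_3(2\eta_0)\cap B(x+y,3)$. Then $Y+w\subset Z$ for all $w\in E_2\cap B(y,1)$, and \eqref{eq:reg} gives $|Z|\lesssim\eta_0^{d-k}\lesssim|Y|$.

Let $\mu_2=\mathcal H^k|_{E_2}$. For the cubes $Q$ of $E_2$ that lie in the cube of generation $0$ containing $y$, set
\[
g_Q=\frac1{\mu_2(Q)}\int_Q\mathbf 1_{Y+w}\,d\mu_2(w).
\]
These functions are supported in $Z$ and form an $L^2(\R^d)$-valued martingale with $\norm{g_Q}_2^2\le|Y|$. Its increments over consecutive blocks of $q$ generations are orthogonal. Hence there are $0\le h<H$ and a cube $Q$ of generation $hq$ whose subcubes $Q'$ of generation $(h+1)q$ satisfy
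\[
\sum_{Q'}\mu_2(Q')\norm{g_{Q'}-g_Q}_2^2\le\mu_2(Q)|Y|/H .
\]
By Cauchy--Schwarz on $Z$, each of them obeys
\[
\norm{g_{Q'}-g_Q}_1\lesssim2^{qk/2}H^{-1/2}|Y|=2^{-q}|Y| .
\]

Let $\rho=2^{-hq}\ge\eta_0$. Take a probability density $\phi$ supported in $B(0,\rho)$ with $\norm{\nabla\phi}_1\lesssim1/\rho$, and put $f=\mathbf 1_Y*\phi$. Then $f$ is supported in $E_1(2\rho)$ and has integral $|Y|$. For $w\in Q'$ we have $\norm{g_{Q'}*\phi-f(\cdot-w)}_1\lesssim2^{-q}|Y|$. Choosing $w_0,\dots,w_{k+1}\in Q$ as in \eqref{eq:simplex}, we deduce that
\[
\norm{f(\cdot-v_l)-f}_1\lesssim2^{-q}|Y|,\qquad1\le l\le k+1 .
\]
Let $\Gamma$ be the set of the $T^{k+1}$ vectors $\sum t_lv_l$ with $t_l\in\{1,\dots,T\}$. For each $v\in\Gamma$,
\[
\int f(z)\mathbf 1_{E_1(2\rho)}(z+v)\,dz\ge(1-CT2^{-q})|Y| .
\]
On the other hand, $z+\Gamma$ is $c\rho$-separated and has diameter $\lesssim T\rho$. By \eqref{eq:reg}, at most $CT^k$ of its points lie in $E_1(2\rho)$. Averaging over $v$ gives $1-CT2^{-q}\le C/T$, which is false for $T$ large and then $q$ large.
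\end{proof}

\begin{lemma}\label{lem:sum}
There is $\sigma\in(0,1)$ such that, for admissible sets $E_1,E_2,E_3$, cubes $Q_1\subset E_1$ and $Q_2\subset E_2$ of generation $0$, and $t>0$,
\[
(\mathcal H^k\times\mathcal H^k)\{(z,w)\in Q_1\times Q_2:\dist(z+w,E_3)\le t\}\lesssim t^\sigma .
\]
\end{lemma}

\begin{proof}
Call two cubes $S\subset Q_1$ and $S'\subset Q_2$ of generation $j$ \emph{close} if $\dist(S+S',E_3)\le2^{-j}$. The parents of a close pair are close. Apply Lemma~\ref{lem:step} at the centres of $S$ and $S'$, after dilating by $2^j/c_0$. It gives $(z,w)\in S\times S'$ with $\dist(z+w,E_3)\ge c_0\eta_02^{-j}$. Fix $q$ with $3\cdot2^{-q}<c_0\eta_0$. The cubes of generation $j+q$ containing $z$ and $w$ are not close, and their product occupies a fixed fraction of $S\times S'$.

So the total measure of the close pairs drops by a fixed factor every $q$ generations. If $t\le2^{-j}$, the set in the statement is covered by the close pairs of generation $j$.
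\end{proof}

We fix this $\sigma$ from now on and draw two consequences.

\begin{lemma}\label{lem:energy}
Let $E$ be admissible, $P\in\D_j$, $\varrho=2^{-j}$ and $\mu_P=\mu|_P$. For every $R>0$,
\[
\int_{|\xi|\le R}|\widehat{\mu_P}(\xi)|^4\,d\xi\lesssim\varrho^{3k-\sigma}R^{d-k-\sigma}.
\]
\end{lemma}

\begin{proof}
By scaling, we may take $\varrho=1$. The case $R\le1$ is trivial. For $R>1$, Plancherel's theorem, applied with the autocorrelation of a ball of radius $1/(2R)$, bounds the integral by
\[
CR^d\mu_P^4\{|z_1+z_2-z_3-z_4|\le1/R\}.
\]
Fix $z_3$. The admissible pairs $(z_1,z_2)$ have measure $\lesssim R^{-\sigma}$, by Lemma~\ref{lem:sum} with $E_3=E+z_3$. The point $z_4$ is then confined to a ball of measure $\lesssim R^{-k}$.
\end{proof}

By the \emph{height} of a triangle we mean its height over a longest side.

\begin{lemma}\label{lem:thin}
Let $E$ be admissible, $Q\in\D_0$ and $0<h\le\Delta\le1$. The triangles in $Q^3$ with diameter at most $\Delta$ and height at most $h$ have $\mu^3$-measure $\lesssim\Delta^{2k}(h/\Delta)^{k-1+\sigma}$.
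\end{lemma}

\begin{proof}
After relabelling the vertices, $z_3$ lies within $2h$ of $(1-t)z_1+tz_2$, where $t=lh/\Delta\le1/2$ and $l\ge0$ is an integer. For $l=0$ these triples have measure $\lesssim\Delta^kh^k$.

Let $l\ge1$. Cover the pairs in $Q^2$ with $|z_1-z_2|\le\Delta$ by $O(\Delta^{-k})$ products of two balls of radius $2\Delta$. We apply Lemma~\ref{lem:sum} to the admissible sets
\[
E_1=\frac{1-t}{t\Delta}E,\qquad E_2=\frac1\Delta E,\qquad E_3=\frac1{t\Delta}E,
\]
covering the two dilated balls by $O(t^{-k})$ and $O(1)$ cubes of generation $0$. In each product, the pairs with $\dist((1-t)z_1+tz_2,E)\le2h$ thus have measure $\lesssim\Delta^{2k}(h/(t\Delta))^\sigma=\Delta^{2k}l^{-\sigma}$. The corresponding triples have total measure $\lesssim\Delta^kh^kl^{-\sigma}$. Now sum over $l\le\Delta/h$.
\end{proof}

\section{A complex family of Cauchy integrals}\label{sec:family}

We return to the setting of Section~\ref{sec:crowded}. Let $\Omega$ be the unit ball in the space of real $(k+1)\times d$ matrices. We write its elements as $\omega=(\Pi,a,b)=(M,b)$ and put
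\[
\zeta(z)=a\cdot z+i\,b\cdot z\in\C .
\]
A slab may carry too much mass, so we make a crude truncation first. Let $F_\omega$ be the set of $z\in Q_0$ such that
\[
\mu\{w\in U(z):|\zeta(z-w)|\le\rho\}\le n^2\rho\,r^{k-1}\qquad\text{for all }\rho\ge r .
\]
With $\chi$ the uniform probability measure on the disc $B(0,r)\subset\C$, we attach to each slab $U$ the planar measure
\[
\nu_U=r^{1-k}\,\zeta_*(\mu|_{F_\omega\cap U})*\chi .
\]
The definition of $F_\omega$ gives, for every disc,
\begin{equation}\label{eq:crude}
\nu_U(B(x,\rho))\lesssim n^2\rho\min(1,\rho/r).
\end{equation}

The truncation removes little mass. For fixed $z$ and $\rho\ge r$, \eqref{eq:small} and \eqref{eq:reg} yield
\[
\int_\Omega\mu\{w\in U(z):|\zeta(z-w)|\le\rho\}\,d\omega
\lesssim r^k+\sum_{D\ge r}D^k\Bigl(\frac rD\Bigr)^{k-1}\min\Bigl(1,\frac\rho D\Bigr)^2\lesssim\rho\,r^{k-1},
\]
with $D$ dyadic. Only $O(n)$ dyadic values of $\rho$ need to be tested, so Chebyshev's inequality gives
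\begin{equation}\label{eq:removed}
|\{\omega\in\Omega:z\notin F_\omega\}|\lesssim1/n,\qquad z\in Q_0 .
\end{equation}

For $|\lambda|<1$, define
\[
I_\omega(\lambda)=\sum_Ur^{k-1}\int\Bigl|\int\frac{d\nu_U(y)}{L_\lambda(x-y)}\Bigr|^2d\nu_U(x).
\]
Applying \eqref{eq:mel} to the image of $\nu_U$ under $L_\lambda$, we get
\begin{equation}\label{eq:curv}
I_\omega(\lambda)=\frac16\sum_Ur^{k-1}\iiint c(L_\lambda x_1,L_\lambda x_2,L_\lambda x_3)^2\,d\nu_U\,d\nu_U\,d\nu_U .
\end{equation}
The first formula shows holomorphic dependence on $\lambda$, and the second gives geometric control. The next proposition combines the two. Its last step is the classical argument for the integral means of Bloch functions; see \cite{Mak} and \cite[Chapter~8]{Po}.

\begin{proposition}\label{prop:means}
If $I_\omega(0)>0$, then for all $p>0$ and $0<\delta<1$,
\[
\frac1{2\pi}\int_0^{2\pi}I_\omega((1-\delta)e^{i\theta})^{-p}\,d\theta\le\delta^{-64p^2}I_\omega(0)^{-p}.
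\]
\end{proposition}

\begin{proof}
By \eqref{eq:curv}, $I_\omega$ does not vanish. It is the squared norm of a holomorphic function with values in a Hilbert space, so $u=\log I_\omega$ is smooth and subharmonic. Since $\det L_\lambda=1-|\lambda|^2$, the integrand in \eqref{eq:curv} equals
\[
\frac{16(1-|\lambda|^2)^2\operatorname{Area}(x_1,x_2,x_3)^2}{|L_\lambda(x_1-x_2)|^2|L_\lambda(x_2-x_3)|^2|L_\lambda(x_3-x_1)|^2}.
\]
For $x\ne0$, the gradient in $\lambda$ of $\log|L_\lambda x|$ is at most $1/(1-|\lambda|)$, and so is that of $\log(1-|\lambda|^2)$. The integrands being non-negative, it follows that $|\nabla u|\le8/(1-|\lambda|)$. With $v=e^{-pu}$ and $q=64p^2$, we obtain
\[
\Delta v=(p^2|\nabla u|^2-p\Delta u)\,v\le\frac{4q}{(1-|\lambda|^2)^2}\,v .
\]
The mean $V(t)$ of $v$ on $|\lambda|=t$, viewed as a radial function, satisfies the same inequality. The function $h(t)=(1-t^2)^{-q}$ satisfies the opposite one, because $\Delta h=4q(1+qt^2)(1-t^2)^{-2}h$. Hence
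\[
\bigl(t(V'h-Vh')\bigr)'=t(h\Delta V-V\Delta h)\le0,
\]
and $V/h$ is non-increasing. Since $h(1-\delta)\le\delta^{-q}$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:origin}
There is $c_1>0$ such that, for $1/n\le\tau\le1$,
\[
|\{\omega\in\Omega:I_\omega(0)<c_1\tau^3n\}|\lesssim\tau^{\sigma/2}.
\]
\end{proposition}

\begin{proof}
Let $S\in\D_j$ be a subcube of $Q_0$ with $j\le n/2$, and put $\ell=2^{-j}$. Let $T_S$ be the set of triples in $S^3$ that lie in a single slab. Call such a triple \emph{thin} if its image under $\zeta$ spans an area at most $\tau\ell^2$. With $m_S=\ell^{3k}(r/\ell)^{2(k-1)}$, we claim that
\begin{equation}\label{eq:thinmean}
\int_\Omega\mu^3(\text{thin triples of }T_S)\,d\omega\lesssim\tau^{\sigma/2}m_S .
\end{equation}

To see this, dilate by $1/\ell$, so that the slabs have width $r'=r/\ell\le\tau$. Consider a triangle of diameter $D$ and height $H$, and let $\Delta$ and $h$ be $\max(D,r')$ and $\max(H,r')$ rounded up to powers of $2$. If the triangle lies in a slab, then $\Pi$ maps its base vector and its height vector, which are orthogonal, into $B(0,Cr')$. By \eqref{eq:small}, the set of such $\Pi$ has measure $\lesssim(r'^2/(\Delta h))^{k-1}$.

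The area of the image under $\zeta$ is $DH/2$ times the absolute determinant of a $2\times2$ matrix formed by orthonormal coordinates of $a$ and $b$. This determinant is at most $t$ on a set of measure $\lesssim t^{1/2}$. Thus the area is at most $\tau$ for a set of $(a,b)$ of measure $\lesssim(\tau/(\Delta h))^{\sigma/2}$. When $H<r'$ this last bound is trivial, since then $\Delta h\lesssim\tau$. By Lemma~\ref{lem:thin}, the rescaled integral is at most a constant times
\[
\sum_{h\le\Delta\le1}\Delta^{2k}\Bigl(\frac h\Delta\Bigr)^{k-1+\sigma}\Bigl(\frac{r'^2}{\Delta h}\Bigr)^{k-1}\Bigl(\frac\tau{\Delta h}\Bigr)^{\sigma/2}
=r'^{2(k-1)}\tau^{\sigma/2}\sum_{h\le\Delta\le1}\Delta^{2-3\sigma/2}h^{\sigma/2}.
\]
The dyadic sum converges, which proves \eqref{eq:thinmean}.

The cube $S$ meets $O((\ell/r)^{k-1})$ slabs. If $\mu(S\cap F_\omega)\ge\mu(S)/2$, H\"older's inequality therefore gives $\mu^3(T_S\cap F_\omega^3)\ge2c_2m_S$ for a constant $c_2>0$. Say that $S$ is \emph{good} for $\omega$ if the triples of $T_S\cap F_\omega^3$ that are not thin have measure at least $c_2m_S$. By \eqref{eq:removed} and \eqref{eq:thinmean}, the set of $\omega$ for which $S$ is not good has measure $\lesssim\tau^{\sigma/2}$. By Chebyshev's inequality, outside a set of $\omega$ of measure $\lesssim\tau^{\sigma/2}$,
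\begin{equation}\label{eq:good}
\sum_{j\le n/2}\ \sum_{S\in\D_j\text{ good}}\mu(S)\gtrsim n .
\end{equation}

Take a triple of $T_S$ that is not thin, and move each of its three planar images by at most $r$. As $r/\ell\le2^{-n/2}$ is much smaller than $\tau$, the new triangle has curvature $\gtrsim\tau/\ell$. A good cube thus contributes to \eqref{eq:curv}, at $\lambda=0$, at least a constant times
\[
r^{k-1}\,r^{3(1-k)}\,m_S\,\tau^2\ell^{-2}=\tau^2\ell^k\approx\tau^2\mu(S).
\]
A triple of diameter $D$ is counted only when $D\le\ell\le D\tau^{-1/2}$, hence $O(1/\tau)$ times. So \eqref{eq:good} implies $I_\omega(0)\gtrsim\tau^3n$.
\end{proof}

\section{Counting pairs with close projections}\label{sec:pairs}

For distinct $z,w\in Q_0$, consider the least $m$ such that the cubes of $\D_m$ containing them are at distance at least $2^{-m}$. Let $W_m$, $m\ge1$, be the set of pairs for which this index is $m$. It is symmetric, it is a union of products of cubes of $\D_m$, and $2^{-m}\le|z-w|\le6\cdot2^{-m}$ on it. For $j\in\mathbb Z$, set
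\begin{gather*}
\NN_{m,j}(z,M)=2^{jk}\mu\{w:(z,w)\in W_m,\ |M(z-w)|\le2^{-j}\},\\
\NN^*_{m,j}=\sup_{j'\le j}\NN_{m,j'},\qquad\kappa_{m,j}(M)=\int\NN_{m,j}(z,M)\,d\mu(z).
\end{gather*}
Sums of the $\kappa_{m,j}$ are conical energies in the sense of \cite{MO,CT}. Our aim is to show that on $G$ they are much smaller than $n$ once the cones are narrow.

\begin{lemma}\label{lem:stop}
There is a constant $C_2$ such that, for $1\le m\le j\le n$,
\[
\int_G\int_{\{z:\,\NN^*_{m,j}(z,M)>C_2K\}}\NN_{m,j}(z,M)\,d\mu(z)\,dM\lesssim Kn^{-9}.
\]
\end{lemma}

\begin{proof}
Put $A=1+3\sqrt{kd}$. For a dyadic cube $J$ in the space of $k\times d$ matrices, with centre $M_J$ and side $2^{-l}$, $0\le l\le j-m$, define
\[
\NN(z,J)=2^{(m+l)k}\mu\{w:(z,w)\in W_m,\ |M_J(z-w)|\le A2^{-m-l}\}.
\]
For $M$ in the closure of $J$ and $(z,w)\in W_m$, we have $|(M-M_J)(z-w)|\le(A-1)2^{-m-l}$. This gives the following facts, the last one by \eqref{eq:small}.
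\begin{enumerate}
\item[(i)] $\NN(z,J)\le2^k\NN(z,\widehat J)$ if $l\ge1$ and $\widehat J$ is the parent of $J$.
\item[(ii)] For $M\in J$,
\[
\NN_{m,m+l}(z,M)\le\NN(z,J)\le2^{(m+l)k}\mu\{w:|M(z-w)|\le2A2^{-m-l}\}.
\]
\item[(iii)] $\int_J\NN_{m,j}(z,M)\,dM\lesssim\NN(z,J)|J|$.
\end{enumerate}

Call $J$ \emph{heavy} for $z$ if $\NN(z,J)>C_2K$. We have $\NN(z,J)\lesssim1$ for $l=0$, and $\NN_{m,j'}\lesssim1$ for $j'\le m$. Take $C_2$ larger than these two bounds and than $C_1(2A)^k$. By (ii), every $M$ with $\NN^*_{m,j}(z,M)>C_2K$ lies in a maximal heavy cube. By (i), such a cube satisfies $\NN(z,J)\le2^kC_2K$. Using (iii), we bound the integral in the statement by
\[
CK\sum_{J\cap G\ne\emptyset}|J|\,\mu\{z:J\text{ is heavy for }z\}.
\]
If $M\in J\cap G$ and $J$ is heavy for $z$, then $z\in B_M$, by (ii) and \eqref{eq:maxa}. Each of the measures in the sum is therefore $\lesssim n^{-10}$, and there are at most $n$ values of $l$.
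\end{proof}

The next lemma uses the familiar device of linearising a family of projections on small pieces, as in \cite{HS}.

\begin{lemma}\label{lem:stab}
For $1\le m\le j<n$ and $l=j-m$,
\[
\int_G|\kappa_{m,j}-\kappa_{m,j+1}|\,dM\lesssim K2^{-\sigma l/6}+Kn^{-9}.
\]
\end{lemma}

\begin{proof}
On $\R^k$, let $\psi=\mathbf 1_{B(0,1)}-2^k\mathbf 1_{B(0,1/2)}$ and $\psi_j(x)=2^{jk}\psi(2^jx)$. Since $\int\psi=0$, we have $|\widehat\psi(\xi)|\lesssim\min(|\xi|,1)$. Put $l'=\lceil2l/3\rceil$, $\rho=2^{-l'}$ and $\varrho=2^{-m-l'}$. Then
\[
\kappa_{m,j}-\kappa_{m,j+1}=\sum_{P,Q}f_{PQ},\qquad f_{PQ}(M)=\int_P\int_Q\psi_j(M(z-w))\,d\mu(w)\,d\mu(z),
\]
where $P,Q\in\D_{m+l'}$ and $P\times Q\subset W_m$. Write $v=z_P-z_Q$. For $M\in\M$, the function $f_{PQ}$ vanishes unless $|Mv|\le3\varrho$.

Say that $P$ is \emph{light} at $M$ if $\NN^*_{m,j}(z,M)\le C_2K$ for some $z\in P$. Let $X_{PQ}$ be the set of $M\in G$ with $|Mv|\le3\varrho$ at which both $P$ and $Q$ are light. Lemma~\ref{lem:stop} and the symmetry of $W_m$ give
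\[
\sum_{P,Q}\int_{G\setminus X_{PQ}}|f_{PQ}|\,dM\lesssim Kn^{-9}.
\]

\emph{Linearisation.} Let $X'_{PQ}$ be the set of matrices $M$ that lie within distance $\rho$ of $X_{PQ}$ and satisfy $|Mv|\le4\varrho$. For $e\in\R^k$ with $|e|\le\varrho$, put $M_e=M+ev^T/|v|^2$. The image of $X'_{PQ}$ under the translation $M\mapsto M_e$ contains $X_{PQ}$. Averaging in $e$, we get
\[
\int_{X_{PQ}}|f_{PQ}|\,dM\lesssim\varrho^{-k}\int_{X'_{PQ}}\int_{|e|\le\varrho}|f_{PQ}(M_e)|\,de\,dM .
\]
For $(z,w)\in P\times Q$,
\[
M_e(z-w)=M(z-w)+e+O(\rho\varrho),\qquad\rho\varrho\le2^{-j}2^{-l/3}.
\]
The error term changes the value of $\psi_j$ only if $M(z-w)+e$ is within $C\rho\varrho$ of one of two spheres of radius at most $2^{-j}$. Therefore
\[
\int_{|e|\le\varrho}|f_{PQ}(M_e)|\,de\le\norm g_1+C2^{-l/3}\varrho^{2k},
\]
where $g(e)=\int_P\int_Q\psi_j(M(z-w)+e)\,d\mu\,d\mu$.

\emph{Use of the additive energy.} Define $\epsilon_P(M)\ge0$ by
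\[
\epsilon_P(M)^2=\varrho^{-3k}\int_{\R^k}|\widehat\psi(2^{-j}\xi)|^2|\widehat{\mu_P}(M^T\xi)|^4\,d\xi .
\]
The function $g$ is supported in a ball of radius $C\varrho$. By Cauchy--Schwarz and Plancherel,
\[
\norm g_1\lesssim\varrho^{k/2}\norm g_2\lesssim\varrho^{2k}(\epsilon_P\epsilon_Q)^{1/2}\le\varrho^{2k}(\epsilon_P+\epsilon_Q).
\]
The image of Lebesgue measure on $\{|M|\le2\}$ under $M\mapsto M^T\xi$ is supported in $B(0,2|\xi|)\subset\R^d$ and has density $\lesssim|\xi|^{-d}$. Lemma~\ref{lem:energy} now gives
\[
\int_{|M|\le2}\epsilon_P^2\,dM\lesssim\varrho^{-\sigma}\int_{\R^k}|\widehat\psi(2^{-j}\xi)|^2|\xi|^{-k-\sigma}\,d\xi\lesssim(2^j\varrho)^{-\sigma}\lesssim2^{-\sigma l/3}.
\]

\emph{Summation.} For fixed $M$ and $P$, there are $O(K)$ cubes $Q$ with $M\in X'_{PQ}$. Indeed, if there is one, then $\NN^*_{m,j}(z,M')\le C_2K$ for some $z\in P$ and some $M'$ with $|M'-M|\le\rho$. All the cubes in question lie in $\{w:(z,w)\in W_m,\ |M'(z-w)|\le C\varrho\}$, and this set has measure $\lesssim K\varrho^k$. The same holds with $P$ and $Q$ exchanged. Since $Q_0$ contains $O(\varrho^{-k})$ cubes $P$,
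\[
\sum_{P,Q}\int_{X_{PQ}}|f_{PQ}|\,dM\lesssim K\sum_P\varrho^k\int_{|M|\le2}(\epsilon_P+2^{-l/3})\,dM\lesssim K2^{-\sigma l/6}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:pairs}
For $0\le l<n$,
\[
\sum_{m=1}^{n-l}\int_G\kappa_{m,m+l}\,dM\lesssim K+Kn2^{-\sigma l/6}.
\]
\end{corollary}

\begin{proof}
If $z\notin S_M$, then $\sum_m\NN_{m,n}(z,M)\le K$. For each $m\le n$, the points of $S_M$ contribute $O(Kn^{-9})$ to $\int_G\kappa_{m,n}$. This follows from Lemma~\ref{lem:stop} where $\NN^*_{m,n}>C_2K$, and from the definition of $G$ elsewhere. Thus
\[
\sum_{m=1}^n\int_G\kappa_{m,n}\,dM\lesssim K .
\]
Now write $\kappa_{m,m+l}=\kappa_{m,n}+\sum_{j=m+l}^{n-1}(\kappa_{m,j}-\kappa_{m,j+1})$ and apply Lemma~\ref{lem:stab}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\Omega_G=\{(M,b)\in\Omega:M\in G\}$, so that $|\Omega_G|\approx|G|$. It remains to estimate $I_\omega$ near the unit circle. Bounding curvature by a conical energy is an idea of Chang and Tolsa \cite{CT}.

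\begin{proposition}\label{prop:boundary}
For $0<\delta\le1/2$,
\[
\int_{\Omega_G}I_\omega(1-\delta)\,d\omega\lesssim K^2(n\delta^{\sigma/6}+\delta^{-2}).
\]
\end{proposition}

\begin{proof}
Write $L=L_{1-\delta}$, so that $L(X+iY)=(2-\delta)X+i\delta Y$, and set
\[
\KK(X+iY)=\frac{\delta^2Y^2}{(|X|+\delta|Y|)^3},\qquad
\Theta_U(x)=\sup_{\rho>0}\frac{\nu_U\{y:|L(y-x)|\le\rho\}}\rho .
\]

\emph{From triples to pairs.} Let $y_t=Lx_t$ for $t=1,2,3$. By symmetry, in \eqref{eq:curv} we may assume that $y_2y_3$ is the longest side. If $\alpha_t$ is the angle between $y_1-y_t$ and the real axis, then
\[
c(y_1,y_2,y_3)\le\frac{2(|\sin\alpha_2|+|\sin\alpha_3|)}{|y_2-y_3|}.
\]
The two terms play the same role, so we keep the first. The integral of $|y_2-y_3|^{-2}$ in $x_3$ over $\{|y_2-y_3|\ge|y_1-y_2|\}$ is $\lesssim\Theta_U(x_2)/|y_1-y_2|$. Since $\sin^2\alpha_2/|y_1-y_2|\approx\KK(x_1-x_2)$, we obtain
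\begin{equation}\label{eq:pairs}
I_\omega(1-\delta)\lesssim\sum_Ur^{k-1}\iint\KK(x_1-x_2)\,\Theta_U(x_2)\,d\nu_U(x_1)\,d\nu_U(x_2).
\end{equation}
By the definition of $\nu_U$, we may parametrise $x_1=\zeta(z)+e_1$ and $x_2=\zeta(w)+e_2$, where $z,w\in F_\omega\cap U$ and $e_1,e_2$ have law $\chi$.

\emph{The points $w\in B_M$.} We have $|Lx|\ge\delta|x|$ and $\KK(x)\le1/(\delta|x|)$. By \eqref{eq:crude}, $\Theta_U\lesssim n^2/\delta$ and $\int\KK(x_1-x_2)\,d\nu_U(x_1)\lesssim n^3/\delta$. These points therefore contribute $\lesssim n^5\delta^{-2}\mu(B_M)\lesssim\delta^{-2}$ to \eqref{eq:pairs}.

\emph{The points $w\notin B_M$.} By \eqref{eq:maxb}, the vertical strip of half-width $\rho$ centred at $x_2$ has $\nu_U$-measure $\lesssim K\rho$. For $\rho<r$ we also use that each translate of $\chi$ gives the strip mass $\lesssim\rho/r$. Hence $\Theta_U(x_2)\lesssim K$. Moreover,
\[
(\KK*\chi*\chi)(X+iY)\lesssim\frac{\delta^2Y^2}{(r+|X|+\delta|Y|)^3}+\frac{r^2}{\delta(r+|X|)^3}.
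\]
Indeed, if $|X|+\delta|Y|\le8r$, the left-hand side is $\lesssim1/(\delta r)$. Otherwise a perturbation of size $2r$ changes the denominator of $\KK$ by a bounded factor, and leaves the numerator $\lesssim\delta^2Y^2+\delta^2r^2$.

By \eqref{eq:maxb}, the second term contributes $\lesssim K^2/\delta$ to \eqref{eq:pairs}. For the first, put $v=z-w$ and $s=r+|Mv|$. If $z$ and $w$ lie in one slab, then $|\Pi v|\le\sqrt k\,r$, and so $r+|a\cdot v|\approx s$. Altogether,
\begin{equation}\label{eq:mainterm}
I_\omega(1-\delta)\lesssim\frac{K^2}{\delta^2}+K\iint\frac{\mathbf 1_{\{|\Pi v|\le\sqrt k\,r\}}}{r^{k-1}}\,\frac{\delta^2(b\cdot v)^2}{(s+\delta|b\cdot v|)^3}\,d\mu(z)\,d\mu(w).
\end{equation}

\emph{Averaging over the matrices.} The last fraction is bounded both by $\delta^2|v|^2/s^3$ and by $(s\delta|b\cdot v|)^{-1/2}$. Its integral over $|b|\le1$ is thus
\[
\lesssim\frac1s\,\Psi\Bigl(\frac s{\delta|v|}\Bigr),\qquad\Psi(t)=\min(t^{1/2},t^{-2}).
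\]
Next, replace $M$ by $OM$ and average over $O\in O(k)$. This preserves $G$ and $s$. The vector $OMv$ is uniformly distributed on a sphere, so the indicator in \eqref{eq:mainterm} has mean $\lesssim(r/s)^{k-1}$. We arrive at
\[
\int_{\Omega_G}I_\omega(1-\delta)\,d\omega\lesssim\frac{K^2}{\delta^2}+K\int_G\iint s^{-k}\,\Psi\Bigl(\frac s{\delta|v|}\Bigr)\,d\mu\,d\mu\,dM .
\]

Split the pairs according to the sets $W_m$. Those with $m>n$ contribute $O(1)$ to the triple integral. Those with $m\le n$ and $|Mv|>2^{-m}$ contribute $O(n\delta^2)$. For each remaining pair, let $l\in[0,n-m]$ be the largest integer with $|Mv|\le2^{-m-l}$; then $s\approx2^{-m-l}$. By Corollary~\ref{cor:pairs}, the remaining pairs contribute
\[
\lesssim\sum_{l\ge0}\Psi(2^{-l}/\delta)\bigl(K+Kn2^{-\sigma l/6}\bigr)\lesssim K+Kn\delta^{\sigma/6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
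We may assume that $n$ is large. Choose
\[
\alpha=\frac\sigma{36},\qquad\delta=n^{-1/3},\qquad K=\delta^{-\alpha},\qquad\tau=\delta^\alpha,\qquad p=\frac\alpha{128}.
\]
Since $\delta^{-2}=n\delta$, Proposition~\ref{prop:boundary} gives
\begin{equation}\label{eq:up}
\int_{\Omega_G}I_\omega(1-\delta)\,d\omega\lesssim n\delta^{4\alpha}.
\end{equation}

Let $\Omega'=\{\omega\in\Omega:I_\omega(0)\ge c_1n\delta^{3\alpha}\}$. By Proposition~\ref{prop:origin}, $|\Omega\setminus\Omega'|\lesssim\delta^{\alpha\sigma/2}$. Replacing $\zeta$ by $e^{-i\theta}\zeta$ is a rotation of $\Omega$. It fixes the slabs and $F_\omega$, and it changes $I_\omega(\lambda)$ into $I_\omega(e^{2i\theta}\lambda)$. In particular it preserves $\Omega'$. Averaging over $\theta$ and applying Proposition~\ref{prop:means}, we get
\begin{equation}\label{eq:down}
\int_{\Omega'}I_\omega(1-\delta)^{-p}\,d\omega\lesssim\delta^{-64p^2}(n\delta^{3\alpha})^{-p}.
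\end{equation}
By H\"older's inequality, \eqref{eq:up} and \eqref{eq:down},
\[
|\Omega_G\cap\Omega'|^{1+p}\lesssim(n\delta^{4\alpha})^p\,\delta^{-64p^2}(n\delta^{3\alpha})^{-p}=\delta^{\alpha p/2}.
\]
Therefore $|G|\lesssim\delta^{\alpha p/4}+\delta^{\alpha\sigma/2}$. The proposition holds with $\gamma_1=\alpha/3$ and $\gamma_2=\alpha p/12$.
\end{proof}

The final step adapts the stacking argument of \cite{NPV}, with Proposition~\ref{prop:main} in place of self-similarity. From here on, $\mu$ is again the measure on all of $E$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\ge1$ be the largest integer with $\eps\le2^{-n^{12}}$, and put $T=n^{11}$ and $K=n^{\gamma_1}$. For $0\le t<T$ and $Q\in\D_{tn}$, apply Proposition~\ref{prop:main} after dilating by $2^{tn}$. We obtain a set $G_Q\subset\M$ with $|G_Q|\lesssim n^{-\gamma_2}$ such that, for $M\in\M\setminus G_Q$, the points $z\in Q$ with
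\begin{equation}\label{eq:stack}
\mu\{w\in Q:|M(z-w)|\le2^{-(t+1)n}\}>K2^{-(t+1)nk}
\end{equation}
have measure greater than $n^{-10}\mu(Q)$.

Fix $M\in\M$. Call a subcube $P\in\D_{(t+1)n}$ of $Q$ \emph{crowded} if it contains a point satisfying \eqref{eq:stack}. If $x$ is within $\eps$ of a crowded cube, then the Hardy--Littlewood maximal function of $M_*\mu$ at $Mx$ is $\gtrsim K$. By the weak type inequality, the images $Mx$ of all such points fill a set of measure $\lesssim1/K$.

Let $R_t$ be what remains of $E$ after removing the crowded cubes of generations at most $tn$. The set $R_T$ consists of $O(2^{Tnk}\mu(R_T))$ cubes of generation $Tn$, and $\eps\le2^{-Tn}$. Hence
\begin{equation}\label{eq:split}
|M(E(\eps))|\lesssim\frac1K+\mu(R_T).
\end{equation}
Let $b_t(M)$ be the total measure of the cubes $Q\in\D_{tn}$ with $M\in G_Q$. Then
\[
\mu(R_t)-\mu(R_{t+1})\ge n^{-10}\bigl(\mu(R_t)-b_t(M)\bigr)\ge n^{-10}\bigl(\mu(R_T)-b_t(M)\bigr).
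\]
Summing over $t$, we find
\[
\mu(R_T)\le\frac{\mu(E)}n+\frac1T\sum_{t=0}^{T-1}b_t(M).
\]
Each $b_t$ has integral $\lesssim n^{-\gamma_2}$ over $\M$. Integrating \eqref{eq:split} and using \eqref{eq:fav}, we conclude that
\[
\Fav(E(\eps))\lesssim n^{-\gamma_1}+n^{-1}+n^{-\gamma_2}.
\]
Since $n\approx(\log(1/\eps))^{1/12}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
Under the open set condition, $E$ satisfies \eqref{eq:reg} by \cite{Hu}. By compactness, $\inf_L\sup_{y\in E}\dist(y,L)>0$, where $L$ runs over the affine $k$-planes. Every set $E\cap B(x,\rho)$ with $x\in E$ and $\rho\le\diam E$ contains a similar copy of $E$ with diameter comparable to $\rho$. This gives \eqref{eq:nf}, and Theorem~\ref{thm:main} applies after scaling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
Suppose that \eqref{eq:nf} holds whenever $2^{-j}\le\rho\le1$, with $j$ large. Let $F\subset[0,1]^{k+1}\subset\R^d$ be the attractor of the homotheties of ratio $2^{-(k+1)/k}$ centred at the vertices of this cube, rescaled to have diameter $1$. By the previous proof it satisfies \eqref{eq:reg} and \eqref{eq:nf}, with constants depending only on $k$. Put
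\[
E'=\bigcup_{Q\in\D_j}\bigl(z_Q+c_02^{-j-2}F\bigr).
\]
The pieces have measure $\approx2^{-jk}$ and mutual distances $\gtrsim2^{-j}$, and $E'$ is within Hausdorff distance $2^{-j}$ of $E$. So $E'$ inherits \eqref{eq:reg} and \eqref{eq:nf} from $E$ for $\rho\ge C2^{-j}$, and from $F$ for smaller $\rho$, with constants independent of $j$. Theorem~\ref{thm:main} gives $t\le\Fav(E'(2^{-j}))\lesssim j^{-c}$, that is, $j\lesssim t^{-1/c}$.
\end{proof}

\section{Sharpness and remarks}\label{sec:remarks}

\begin{remark}
By Mattila's lower bound \cite{Ma1}, the estimate in Theorem~\ref{thm:main} is optimal apart from the value of $c$, which cannot exceed $1$. The value $c=1$ fails for the four-corner set \cite{BaV}. Our exponent is a small multiple of $\sigma^2$ and is not claimed to be sharp. In particular, it does not improve the known exponents for special sets, and we do not prove the bound $N^{-1+o(1)}$ predicted in \cite{La}.
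\end{remark}

\begin{remark}
Pure unrectifiability alone gives no rate of decay \cite{Wi}, so a quantitative hypothesis such as \eqref{eq:nf} is needed. It enters only through Lemma~\ref{lem:step}. We use it at every scale, and we obtain no estimate for regular sets that are non-flat only along a sparse sequence of scales.
\end{remark}

\begin{remark}
Holomorphy is what allows an arbitrarily small exponent in the lower bound near the circle. The gradient estimate in Proposition~\ref{prop:means} gives only $I_\omega(\lambda)\ge(1-|\lambda|)^8I_\omega(0)$, which is too weak to compete with the gain $\delta^{\sigma/6}$. Subharmonicity improves the exponent $8$ to any $\alpha>0$, outside a polynomially small set of directions.
\end{remark}

\end{document}
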